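\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\supp}{\operatorname{supp}}

\title[A Loewner equation in three dimensions]
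{A stochastic Loewner equation with one-dimensional noise\\ for three-dimensional loop-erased random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Loop-erased random walk grows at its tip with weights given by a harmonic function. We show that this rule survives in the three-dimensional scaling limit and determines it. When the limiting curve is parametrized by capacity, the Green function of its complement solves a Loewner-type equation driven by the Martin kernel at the tip, and the curve is the only one for which this kernel is a local martingale. This solves the problem of continuum Laplacian-$1$ motion stated by Cai, Li and Shiraishi, which is the case $b=1$ of a question of Lawler. We then prove that the equation has one-dimensional noise, just as SLE does: every martingale of the curve is a stochastic integral against a single real continuous martingale. Both results use a boundary Harnack principle that holds simultaneously for all closed subsets of a Brownian trace.
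\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection*{Background and motivation}
Loop-erased random walk (LERW) \cite{Law80} is also a growth process. Given its past, it moves to a neighbour $y$ of its tip with probability proportional to the chance that a random walk from $y$ escapes without hitting the past \cite{Law87}. In the plane this description passes to the limit. Schramm \cite{Sch00} encoded the limiting curve by Loewner's equation, and Lawler--Schramm--Werner \cite{LSW04} used the martingale property of the Poisson kernel at the tip to show that the driving function is a one-dimensional Brownian motion.

In three dimensions the scaling limit was constructed by Kozma \cite{Koz07}. Sapozhnikov--Shiraishi \cite{SS18} proved that it is a simple curve, and Li--Shiraishi \cite{LS} proved convergence of the parametrized curves. Building on work of Cai \cite{Cai26}, Cai--Li--Shiraishi \cite{CLS26} showed that the limit is the only curve that turns into a Brownian trace when the loops of an independent loop soup are attached to it. Following them, we call it \emph{loop-erased Brownian motion} (LEBM).

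Their characterization concerns the finished curve and does not say how it grows. Lawler \cite{Law06} asked for a three-dimensional continuum version of the Laplacian-$b$ walks, of which LERW is the case $b=1$; see \cite{PSW26} for a recent field-theoretic approach. For $b=1$, the problem is stated in \cite[Remark~1.5]{CLS26} in three parts: define the harmonic weights at the random tip, show that they do not depend on a regularization, and prove existence and uniqueness of the growth law.

We solve this problem, and we determine how much noise the growth uses. A curve in space might be expected to need three Brownian motions, or infinitely many. It needs one.

\subsection*{Main results}
Let $G(x,y)=|x-y|^{-1}$, and normalize Newtonian capacity so that a ball of radius $r$ has capacity $r$. For a curve $\eta$, put $K_t=\eta[0,t]$. Let $G_t$ be the Green function of $\R^3\setminus K_t$, and let $h_t(x)$ be the probability that Brownian motion from $x$ never hits $K_t$. An arc does not disconnect $\R^3$, so $h_t>0$ off $K_t$ when $\eta$ is simple.

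Call a simple continuous curve $\eta:[0,\infty)\to\R^3$ from $0$ to $\infty$ a \emph{Loewner curve} if the following hold.
\begin{enumerate}[label=(L\arabic*),leftmargin=3em]
\item $\Cp(K_t)=t$, and for $t>0$ the tip $\eta_t$ is a regular point of $K_t$.
\item For all $t\ge0$ and $x\notin K_t$, the \emph{Martin kernel at the tip}
\[
 M_t(x)=\lim_{w\to\eta_t,\ w\notin K_t}\frac{G_t(w,x)}{h_t(w)}
\]
exists in $(0,\infty)$, and it is continuous in $(t,x)$.
\end{enumerate}
The limit in (L2) is unrestricted, so it involves no regularization. The name is justified by Lemma~\ref{lem:hadamard}: every Loewner curve satisfies
\begin{equation}\label{eq:loewner}
 \partial_tG_t(x,y)=-M_t(x)M_t(y),\qquad \partial_th_t(x)=-M_t(x).
\end{equation}
On the lattice, the harmonic growth rule says that the discrete kernel $M$ is a martingale; see Section~\ref{sec:existence}. Our first theorem shows that the continuum version of this rule is well posed.

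\begin{theorem}\label{thm:wellposed}
\leavevmode
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=2.4em]
\item LEBM from $0$ to $\infty$, parametrized by capacity, is almost surely a Loewner curve. For every $x\ne0$, the process $(M_t(x))_{t\ge0}$ is a continuous local martingale.
\item Conversely, let $\eta$ be a random Loewner curve adapted to some filtration. Suppose that, for every $x\neq0$, $M_t(x)$ is a local martingale until $\eta$ hits $x$. Then $\eta$ has the law of LEBM.
\end{enumerate}
\end{theorem}

The second theorem is our main result. Let $(\F_t)$ be the usual augmentation of the filtration of LEBM.

\begin{theorem}\label{thm:noise}
There is a real continuous $(\F_t)$-local martingale $W$ such that every $(\F_t)$-local martingale is a constant plus a stochastic integral against $W$. In particular, there are predictable processes $k_t(x)$ such that
\begin{equation}\label{eq:sle}
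 \partial_tG_t(x,y)=-M_t(x)M_t(y),\qquad \mathrm dM_t(x)=k_t(x)\dd W_t .
\end{equation}
\end{theorem}

After the time change by its bracket, $W$ is a one-dimensional Brownian motion. We add two comments on the meaning and the limits of these results.

\begin{remark}[Comparison with SLE]
For planar $\mathrm{SLE}_2$, the first equation in \eqref{eq:sle} is Hadamard's variational formula, a form of Loewner's equation; see \cite{IK13}. There $M_t$ is the Poisson kernel at the tip and $k_t$ is its derivative along the boundary. The noise is one-dimensional because the boundary is.

In space, the closest analogue of the driving function is the $\R^3$-valued local martingale $X$ in the expansion
$M_t(x)=|x|^{-1}+X_t\cdot x\,|x|^{-3}+O(|x|^{-3})$.
Its law is rotation invariant. Theorem~\ref{thm:noise} says that at each instant it nevertheless moves along a single line, which is selected by the past of the curve.
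\end{remark}

\begin{remark}[What is not proved]
The uniqueness in Theorem~\ref{thm:wellposed} is uniqueness in law. We do not show that $\eta$ is a measurable function of $W$, and we have no formula for $k_t$. We do not treat $b\ne1$.
\end{remark}

\subsection*{Proof architecture}
The argument has three steps.
\begin{enumerate}[label=(\roman*),leftmargin=2.4em]
\item \emph{Harmonic functions at the tip.} LEBM lies in a Brownian trace. Section~\ref{sec:bhp} shows that, around every point and at most scales, all closed subsets of the trace satisfy a boundary Harnack principle with the same constants. For the trace itself, a boundary Harnack principle is due to Gao--Li--Li--Liu--Liu \cite{GLLLL24}, and its relevance here was pointed out in \cite{CLS26}. We prove the version we need directly, using the box argument of Bass--Burdzy \cite{BB91}.

\item \emph{The growth law.} Existence comes from the lattice martingale. For uniqueness, we build from $M$ an analogue of the restriction martingales of \cite{LSW03}. Its terminal value gives the identity that characterizes LEBM in \cite{CLS26}. This is the route proposed in \cite[Remark~1.5]{CLS26}, and it is carried out in Section~\ref{sec:law}.

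\item \emph{One-dimensional noise.} If the noise had rank at least two, some complex combination of the kernels would be nearly a conformal martingale on short time intervals. In Section~\ref{sec:restart} we steer the curve along an almost invisible thread to a free point, where it starts afresh. There a conformal martingale is impossible, because a set of positive capacity distorts linear functions in a non-conformal way. Section~\ref{sec:noise} applies this at typical times. The phenomenon of martingale dimension one was discovered by Kusuoka \cite{Kus89} for diffusions on fractals, and our blow-up at typical times is inspired by Hino \cite{Hin08}.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

This section fixes notation, states the results on LERW that we use, and proves two deterministic lemmas.

\subsection{Notation and conventions}
Brownian motion is denoted by $Z$, its hitting time of $K$ by $T_K$, and the trace of a Brownian motion from $0$ by $\Gamma$. For compact $K$, let $h_K(x)=\Pp^x(T_K=\infty)$ and
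\[
 u^K(x)=u(x)-\E^x[u(Z_{T_K});\,T_K<\infty].
\]
Thus $h_K=1^K$, and $G_K(\cdot,y)=G(\cdot,y)^K$ is the Green function of the complement. As $|x|\to\infty$,
\begin{equation}\label{eq:infinity}
 |x|(1-h_K(x))\to\Cp(K),\qquad |x|\,G_K(x,y)\to h_K(y).
\end{equation}
A harmonic function on $U\setminus K$ \emph{vanishes on $K$} if it is bounded and tends to zero at the regular points of $K\cap U$. We extend it by zero. For disjoint closed sets, $m(K,A)$ is the mass of the Brownian loops \cite{LW04} in $\R^3$ that meet both $K$ and $A$. Positive constants $c,C$ may change from line to line.

For $e,e'\in\C^3$, the product $e\cdot e'=\sum_ie_ie_i'$ is bilinear. The bracket $\langle N,N'\rangle$ of complex local martingales is also bilinear. Thus $N$ is conformal when $\langle N,N\rangle\equiv0$.

\subsection{Loop-erased random walk}
Let $\gamma=\gamma^\delta$ be the loop erasure of an infinite simple random walk from $0$ on $\delta\Z^3$, where $\delta\to0$ along negative powers of two.

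\begin{fact}\label{fact}
\leavevmode
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=2.4em]
\item The curves $\gamma^\delta$ converge in law, locally uniformly after reparametrization, to a simple curve $\eta$ from $0$ to $\infty$. Its law is invariant under rotations and dilations. See \cite{Koz07,SS18}, \cite[Theorem~10.1]{LS} and \cite[Appendix~A]{CLS26}.
\item The law of the trace $K$ of $\eta$ is the only law on simple curves from $0$ to $\infty$ such that
\begin{equation}\label{eq:recovery}
 \E\big[\one_{\{K\cap A=\varnothing\}}e^{-m(K,A)}\big]=\Pp(\Gamma\cap A=\varnothing)
\end{equation}
for all compact $A$. See \cite[Lemma~A.1 and its proof]{CLS26}.
\item For every $R$ there are $\alpha,C>0$ such that, for small $\eps$ and then small $\delta$, the following holds outside an event of probability $C\eps$. If $\gamma[0,n]\subset B(0,R)$ has diameter at least $\eps^{1/4}$ and $\dist(x,\gamma[0,n])\le\eps^2$, then an independent walk from $x$ travels distance $\sqrt\eps$ without hitting $\gamma[0,n]$ with probability at most $\eps^\alpha$. This follows from \cite[Lemmas~3.2--3.3]{SS18} by the union bound in \cite[Section~3]{CLS26}.
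\end{enumerate}
\end{fact}

Both sides of \eqref{eq:recovery} are avoidance probabilities of random closed sets containing $0$. It is therefore enough to check \eqref{eq:recovery} when $A$ has smooth boundary and $0\notin A$. Since LERW lies in the trace of its walk, we may couple $\eta$ with $\Gamma$ so that $\eta\subset\Gamma$. In particular, $\eta$ almost surely avoids any fixed point other than $0$, and it meets any fixed line through $0$ only at $0$.

The bound in (c) passes to $\eta$ and Brownian motion. By the Borel--Cantelli lemma, almost surely every point of every nontrivial initial segment of $\eta$ is regular for that segment. Hence all subarcs have positive capacity, and the capacity of $\eta[0,t]$ is strictly increasing. It is continuous by subadditivity, and it tends to infinity by scale invariance. We parametrize $\eta$ by it, so (L1) holds.

Finally, couple $\gamma^\delta$ with $\eta$, and couple a walk with a Brownian motion. By (c), once the walk and the Brownian motion come close to an initial segment, both hit it nearby with high probability. It follows that the discrete escape probabilities and normalized capacities of initial segments converge in probability to $h_t(x)$ and $t$. The convergence is uniform in $x$ and locally uniform in $t>0$.

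\subsection{Two deterministic lemmas}
The first lemma is the Loewner equation.

\begin{lemma}\label{lem:hadamard}
Every Loewner curve satisfies \eqref{eq:loewner} for $x,y\notin K_t$.
\end{lemma}

\begin{proof}
Let $\omega(x,\cdot)$ be the law of $Z_{T_{K_{t+s}}}$ from $x$, restricted to $P=K_{t+s}\setminus K_t$. By the strong Markov property,
\begin{equation}\label{eq:increments}
 (h_t-h_{t+s})(x)=\int\omega(x,\mathrm dw)h_t(w),\qquad
 (G_t-G_{t+s})(x,y)=\int\omega(x,\mathrm dw)G_t(w,y).
\end{equation}
As $s\downarrow0$, (L2) gives $G_t(w,y)=(M_t(y)+o(1))h_t(w)$ uniformly on $P$. By Harnack's inequality this is locally uniform in $y$. Therefore
\[
 (G_t-G_{t+s})(x,y)=(M_t(y)+o(1))\,(h_t-h_{t+s})(x),
\]
uniformly in $x$. Letting $x\to\infty$ and using \eqref{eq:infinity}, we get $(h_t-h_{t+s})(y)=(M_t(y)+o(1))s$. This identifies both right derivatives. The functions and their right derivatives are continuous in $t$, so \eqref{eq:loewner} follows.
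\end{proof}

The second lemma controls the tip when a free ball touches it. Nothing is assumed about $K$ outside the ball.

\begin{lemma}\label{lem:freeball}
Suppose that $B(y,r)\cap K=\varnothing$ and that $v$ is harmonic in $B(y,2r)\setminus K$ and vanishes on $K$. Then, on $B(y,r)$,
\[
 |v|\le C\,\frac{h_K}{h_K(y)}\,\sup_{B(y,2r)}|v| .
\]
\end{lemma}

\begin{proof}
On $\overline B(y,r/2)$ this is Harnack's inequality. From any other $w\in B(y,r)$, stop $Z$ on $K$ or on the spheres of radii $r/2$ and $2r$ about $y$. Let $g_1$ and $g_2$ be the probabilities of stopping on the inner and the outer sphere. The harmonic function $r|x-y|^{-1}-1$ is positive at $w$ and nonpositive on $K$. Optional stopping gives $g_2\le2g_1$. Now use $|v(w)|\le(g_1+g_2)\sup|v|$ and $h_K(w)\ge c\,g_1h_K(y)$.
\end{proof}

\section{A boundary Harnack principle for subsets of the Brownian trace}\label{sec:bhp}

We isolate two geometric conditions that pass to subsets. We show that the Brownian trace satisfies them at most scales, and that they imply the estimates we need.

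\subsection{Tame sets}
Write $\ell=\ell(s)=\log^2(1/s)$. A closed set $K$ is \emph{$(R,\lambda)$-tame at $(0,1)$} if the following hold for all $0<s\le1/\lambda$ and all $y,y'$ in the annulus $\{1/R<|x|<R\}$.
\begin{enumerate}[label=(T\arabic*),leftmargin=3em]
\item The points at distance less than $s$ from $K$ fill at most half of the volume of $B(y,s\ell)$.
\item If $|y-y'|\le s\ell^2$, then some line segment from $\overline B(y,s)$ to $\overline B(y',s)$ stays at distance at least $s^{11/10}$ from $K$.
\end{enumerate}
Tameness at $(z,r)$ means that $(K-z)/r$ is tame at $(0,1)$. We always take $\lambda$ so large that only $K\cap\{1/(2R)<|x|<2R\}$ matters. Tameness is preserved under passing to subsets, increasing $\lambda$, and taking Hausdorff limits.

We use two standard facts about Brownian motion.

First, let $U\Subset U'$ be concentric balls or annuli. Cut the path into excursions, each starting when it enters $\overline U$ and ending when it next leaves $U'$. Given their endpoints, the excursions are independent. By Harnack's inequality, the law of the part of each excursion in $U$ is at most $C$ times the corresponding law for an unconditioned motion with the same starting point. We call this \emph{decoupling}.

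Second, consider a count of visited sets or of crossings whose mean is at most $a\ge1$ from every starting point. By the strong Markov property, it exceeds $ta$ with probability at most $Ce^{-ct}$.

\begin{lemma}\label{lem:onescale}
Fix $k$ and $R$. The union of $k$ independent Brownian traces is $(R,\lambda)$-tame at $(0,1)$ with probability tending to one as $\lambda\to\infty$, uniformly in the starting points.
\end{lemma}

\begin{proof}
After strengthening (T1) and (T2) by constant factors, it suffices to treat dyadic $s$ and points $y,y'$ on a grid of mesh $s/10$. We show that each condition then fails with probability smaller than any power of $s$. Put $n=\log(1/s)$.

The mean number of cubes of side $s$ in $B(y,2s\ell)$ visited by a Brownian motion is $O(\ell^2)$. For (T1) to fail, one of the motions must visit $c\ell^3$ cubes. This has probability at most $Ce^{-cn^2}$.

For (T2), put $L=s\ell^2$ and project along $y'-y$. It suffices that the projection of the traces inside $B(y,2L)$ misses some disc of radius $Cs^{11/10}$ centred within distance $s/2$ of the projection of $y$. Outside an event of probability $Ce^{-cn^{1.1}}$, there are at most $n^{1.1}$ excursions from $B(y,2L)$ to $\partial B(y,8L)$. By decoupling, at the cost of a factor $C^{n^{1.1}}$, we may replace their projections by independent planar Brownian motions stopped on leaving a disc of radius $8L$.

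Place $J\asymp s^{-1/10}$ disjoint discs of radius $b=s^{21/20}$ in the disc of radius $s/2$. A \emph{crossing} starts within distance $b/2$ of the centre of one of these discs and ends on leaving that disc. The planar Green function shows that one motion makes $O(J\log n)$ crossings on average. The total number of crossings therefore exceeds $Jn^{1.5}$ with probability at most $e^{-n^{1.4}}$.

Otherwise at least $J/3$ discs contain no starting point and have at most $2n^{1.5}$ crossings. Given their endpoints, the crossings are independent. In these discs, each crossing hits the concentric disc of radius $Cs^{11/10}$ with probability at most $C/n$. Each of the $J/3$ small discs is thus missed with probability at least $e^{-C\sqrt n}$, independently. The probability that all are hit is at most $\exp(-cJe^{-C\sqrt n})$. Both error terms remain superpolynomially small after multiplication by $C^{n^{1.1}}$.
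\end{proof}

The proof also shows that, almost surely, $\Gamma$ is $(R,\lambda)$-tame at any given $(z,r)$ for some $\lambda$, simultaneously for all $z,r,R$. The next proposition gives a deterministic $\lambda$ at most scales.

\begin{proposition}\label{prop:most}
For all $R$ and $\theta>0$ there is $\lambda$ such that the following holds almost surely. For every bounded set $S$, all large $n$ and all $z\in S$, the trace $\Gamma$ is $(R,\lambda)$-tame at $(z,2^{-j})$ for all but at most $\theta n$ of the indices $j\le n$.
\end{proposition}

\begin{proof}
After doubling $R$, it is enough to consider $O(2^{3n})$ grid points $z$. Fix one. Let $k_j$ be the number of excursions associated with the annuli about $z$ of radii $2^{-j}(2R)^{\pm1}$ and $2^{-j}(4R)^{\pm1}$. Observed at dyadic radii, $\log|Z-z|$ is a random walk with outward drift. Hence $\sum_{j\le n}k_j\le Cn$ outside an event of probability $C2^{-4n}$. In that case $k_j>k_0:=2C/\theta$ for at most $\theta n/2$ indices.

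Split the indices into $q=q(R)$ residue classes, so that the larger annuli within a class are disjoint. Given the endpoints of all excursions of one class, the tameness events of that class are independent. By decoupling and Lemma~\ref{lem:onescale}, those with $k_j\le k_0$ fail with probability at most $p(\lambda)$, where $p(\lambda)\to0$. More than $\theta n/2$ of them fail with probability at most $q2^np(\lambda)^{\theta n/(2q)}$. This is at most $C2^{-4n}$ for large $\lambda$. Conclude by a union bound and the Borel--Cantelli lemma.
\end{proof}

\subsection{Harmonic functions near a tame set}
Put $F_\rho=\{x:\dist(x,K)\ge\rho\}$. The next lemma says that harmonic functions near a tame set are controlled by their values on these free regions.

\begin{lemma}\label{lem:bhp}
Let $K$ be $(R,\lambda)$-tame at $(0,1)$, and let $V\Subset V'\Subset\{1/R<|x|<R\}$ be open annuli centred at $0$. Let $v$ and $h>0$ be harmonic in $V'\setminus K$ and vanish on $K$. The following hold, with constants that depend only on $V,V',R,\lambda$ and the indicated parameters.
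\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=2.4em]
\item The set $F_\rho\cap V$ is nonempty for $\rho\le c$. Any two of its points are joined in $F_{c(\rho)}\cap V'$ by a polygonal path with at most $C(\rho)$ segments.
\item We have $\sup_Vh\le C(\rho)h(y)$ for every $y\in F_\rho\cap V$.
\item For every $\eps>0$ there is $\rho>0$ such that, on $V\setminus K$,
\[
 \frac{|v|}h\le\frac{C(\eps)\sup_{F_\rho\cap V'}|v|+\eps\sup_{V'}|v|}{\sup_Vh}.
\]
\item If $v\ge0$, then $\sup_{V\setminus K}(v/h)\le C\inf_{V\setminus K}(v/h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an annulus $V''$ with $V\Subset V''\Subset V'$. Let $s$ be small. By (T1), $F_s$ meets every ball of radius $s\ell$ centred in $V'$. By (T2), two points of $F_{2s}$ at distance at most $s\ell^2$ are joined by three segments in $F_{s^{11/10}}$. Following a path in $V$ by such steps proves (a).

Fix $y_0\in F_{\rho_0}\cap V$ with $\rho_0\ge c$. If $y\in V''\cap F_s$, the same steps lead from $y$ to points of $F_{2s},F_{4s},\dots$, and then to $y_0$. This gives a Harnack chain in $V'\setminus K$ with at most $Cs^{-1/8}$ balls. Hence
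\begin{equation}\label{eq:chain}
 \exp(-Cs^{-1/8})\le h(y)/h(y_0)\le\exp(Cs^{-1/8}).
\end{equation}
By (T1), Brownian motion reaches $F_s$ before moving distance $2s\ell$ with probability at least $c$. Iterating, for $y\in V''$ and $a\le c$,
\begin{equation}\label{eq:thin}
 \Pp^y(Z\text{ moves distance }a\text{ before hitting }F_s)\le C\exp(-cas^{-7/8}).
\end{equation}

For (b), normalize $h(y_0)=1$ and suppose that $h(y)=H$ is large. By \eqref{eq:chain}, $h\le H/2$ on $F_s\cap V''$ for $s=C(\log H)^{-8}$. Optional stopping then gives a point within distance $C(\log H)^{-7}$ of $y$ where $h\ge(1+c)H$. Repeat this step. If $y\in V$ and $H$ exceeds a constant, the displacements sum to less than $\dist(V,\partial V'')$. This contradicts the boundedness of $h$. Together with (a), it proves (b).

For (c), let $g(y)$ be the probability of hitting $\overline B(y_0,\rho_0/2)$ before $K\cup\partial V'$. It satisfies the lower bound in \eqref{eq:chain}. Let $\omega_\rho(y)$ be the probability of leaving $V''$ before hitting $K\cup F_\rho$. Choose decreasing annuli with $V\subset V_j\Subset V''$ and $\dist(V_{j+1},\partial V_j)\ge cj^{-2}$, and put
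\[
 a_j=\sup\{\omega_\rho(y)/g(y):y\in V_j,\ g(y)\ge e^{-2^j}\}.
\]
From $y\in V_{j+1}$, run $Z$ until it hits $K\cup F_\rho\cup\{g\ge e^{-2^j}\}$ or moves distance $cj^{-2}$. In $V''$, the set $\{g<e^{-2^j}\}$ lies within distance $C2^{-8j}$ of $K$. So \eqref{eq:thin} gives
\[
 a_{j+1}\le a_j+C\exp(2^{j+1}-cj^{-2}2^{7j}).
\]
The last terms are summable. For fixed $j$, \eqref{eq:thin} also shows that $a_j\to0$ as $\rho\to0$, uniformly in $K$. Thus $\omega_\rho\le\eps g$ on $V$ for small $\rho$. Since $g\ge c(\rho)$ on $F_\rho\cap V''$, optional stopping gives
\[
 |v|\le\Big(C(\rho)\sup_{F_\rho\cap V''}|v|+\eps\sup_{V'}|v|\Big)g\quad\text{on }V.
\]
By (b), $h\ge c\,g\sup_Vh$. This proves (c).

Finally, apply (c) and (b) with an intermediate annulus. This gives $v/h\le Cv(y_0)/h(y_0)$ on $V\setminus K$. Exchanging $v$ and $h$ proves (d).
\end{proof}

We now combine the two estimates. The constants do not depend on the subset of $\Gamma$, which gives continuity in time as well as in space.

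\begin{proposition}\label{prop:continuity}
Almost surely, for every bounded set $S$ and all small $r_0>0$, there are $C<\infty$, a finite set $\mathcal Y\subset\R^3\setminus\Gamma$, and a function $o(r)\to0$ as $r\to0$, with the following property. Let $K\subset\Gamma$ be closed and $z\in S$. Let $v$ and $h>0$ be harmonic in $B(z,r_0)\setminus K$ and vanish on $K$. Then
\[
 \osc_{B(z,r)\setminus K}(v/h)\le o(r)\,\frac{C\sup_{B(z,r_0)}|v|}{\min_{\mathcal Y\cap B(z,r_0)}h}.
\]
In particular, LEBM is almost surely a Loewner curve. Moreover, $G_t(w,x)/h_t(w)$ extends continuously to all $(t,w,x)$ with $x\notin K_t\cup\{w\}$.
\end{proposition}

\begin{proof}
We may take $v$ real. Apply Proposition~\ref{prop:most} with $R=8$ and $\theta=1/10$. For each $z\in S$, there is a tame scale below $r_0/8$ and above a bound independent of $z$. At that scale, Lemma~\ref{lem:bhp}(c) and the maximum principle bound $|v/h|$ near $z$ by the fraction on the right.

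Let $r$ be a smaller tame scale. Apply Lemma~\ref{lem:bhp}(d) to $v-ah$ and $a'h-v$, where $a$ and $a'$ are the infimum and supremum of $v/h$ on $B(z,4r)\setminus K$. With the maximum principle, this shows that the oscillation on $B(z,r)$ is at most $1-c$ times that on $B(z,4r)$. The number of tame scales between $r$ and $r_0$ tends to infinity uniformly in $z$, and the estimate follows.

Now take $K=K_t$, $v=G_t(\cdot,x)$ and $h=h_t$. The ratios are equicontinuous in $w$, locally uniformly in $(t,x)$. They are continuous in $(t,x)$ for $w$ in the dense set $\R^3\setminus\Gamma$. This gives the continuous extension. Its value at the tip is positive by Lemma~\ref{lem:bhp}(d), so (L2) holds.
\end{proof}

\section{Existence and uniqueness of the growth law}\label{sec:law}

In this section we prove Theorem~\ref{thm:wellposed}, and we derive two consequences needed later.

\subsection{The martingale property}\label{sec:existence}

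\begin{proof}[Proof of Theorem~\ref{thm:wellposed}\textnormal{(a)}]
By Proposition~\ref{prop:continuity}, only the martingale property remains. Let $G^\delta_n$, $h^\delta_n$ and $t_n$ be the normalized lattice Green function, escape probability and capacity associated with $\gamma[0,n]$. Put
\[
 M^\delta_{n+1}(x)=G^\delta_n(\gamma_{n+1},x)/h^\delta_n(\gamma_{n+1}).
\]
The proof of Lemma~\ref{lem:hadamard}, applied to the single point $\gamma_{n+1}$, gives the exact identity
\begin{equation}\label{eq:discrete}
 h^\delta_n(x)-h^\delta_{n+1}(x)=M^\delta_{n+1}(x)\,(t_{n+1}-t_n).
\end{equation}
Given $\gamma[0,n]$, the next point is a neighbour $y$ of $\gamma_n$ with probability proportional to $h_n^\delta(y)$. For $x\notin\gamma[0,n]$, therefore,
\[
 \E\big[M^\delta_{n+1}(x)\mid\gamma[0,n]\big]
 =\frac{\sum_{y\sim\gamma_n}G^\delta_n(y,x)}{\sum_{y\sim\gamma_n}h^\delta_n(y)}=M^\delta_n(x).
\]
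The last equality comes from decomposing at the last visit to $\gamma_n$.

Stop when $\gamma$ comes within distance $\eps$ of $x$ or when $h_n^\delta(x)\le\eps$. Until then, Harnack's inequality gives
\[
 G^\delta_n(y,x)\le C_\eps\,\Pp^y\big(\text{hit }B(x,\eps/2)\text{ before }\gamma[0,n]\big)\le C'_\eps\, h_n^\delta(y)
\]
for $y$ next to the tip. So the stopped martingale is bounded uniformly in $\delta$.

Index it by capacity. By \cite{MZ84}, along a subsequence it converges jointly with the curve, in the topology of convergence in measure, to a martingale for the joint filtration. By \eqref{eq:discrete}, the convergence of escape probabilities, and \eqref{eq:loewner}, the limit equals $M_t(x)$ until $\eta$ comes within $2\eps$ of $x$ or $h_t(x)\le2\eps$. Since $M(x)$ is adapted to $\eta$ and $\eta$ never hits $x$, letting $\eps\to0$ proves the claim.
\end{proof}

\subsection{The restriction martingale}
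In this subsection, $\eta$ is any curve as in Theorem~\ref{thm:wellposed}(b). Fix a compact set $A\not\ni0$ with smooth boundary, and let $\sigma_A$ be its hitting time by $\eta$. For $t<\sigma_A$, write
\[
 R_tv(x)=\E^x[v(Z_{T_A});T_A<T_{K_t}].
\]
There are measures $\mu_t,\nu_t$ on $\partial A$ with $G_t\mu_t=R_th_t$ and $G_t\nu_t=R_tM_t$. Their densities are $(4\pi)^{-1}$ times the normal derivatives of $h_{K_t\cup A}=h_t-R_th_t$ and of $M_t-R_tM_t$. Put
\[
 Q_t=\lim_{w\to\eta_t}\frac{h_{K_t\cup A}(w)}{h_t(w)}=1-\int M_t\dd\mu_t\in[0,1],
 \qquad q_t=\int M_t\dd\nu_t .
\]
All these quantities are continuous in $t$.

\begin{proposition}\label{prop:restriction}
The process $\Pi_t=Q_te^{-m(K_t,A)}$, extended by $0$ for $t\ge\sigma_A$, is a bounded martingale. Its terminal value is $\one_{\{\sigma_A=\infty\}}e^{-m(K_\infty,A)}$, where $K_\infty$ is the full trace.
\end{proposition}

\begin{proof}
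\emph{Step 1: the derivative of $\mu_t$.}
Let $P$ and $\omega$ be as in \eqref{eq:increments}, and let $\omega^A$ be the same hitting measure for Brownian motion killed on $A$. On $P$ we have $h_{K_t\cup A}=(Q_t+o(1))h_t$. Decomposing at $T_A$ and using \eqref{eq:loewner}, we also have
\[
 \int\omega^A(x,\mathrm dw)h_t(w)=s\big(M_t(x)-R_tM_t(x)+o(1)\big),
\]
uniformly for $x$ near $\partial A$. Hence the right derivative of $h_{K_t\cup A}$ is $-Q_t(M_t-R_tM_t)$, uniformly near $\partial A$. These are harmonic functions vanishing on a smooth boundary, so we may take normal derivatives. We obtain $\partial_t\mu_t=-Q_t\nu_t$.

\emph{Step 2: the derivative of the loop mass.}
Let $p(w,a)$ be the density on $\partial A$ of the hitting distribution of $A$ from $w$, with killing on $K_t$. It is $(4\pi)^{-1}$ times the normal derivative of $G_{K_t\cup A}(w,\cdot)$. By (L2), $p(w,a)/h_t(w)\to\nu_t(a)$ uniformly as $w\to\eta_t$. The kernel of a round trip from $A$ to $P$ and back is therefore
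\[
 \kappa(a,a')=\int\omega(a,\mathrm dw)\,p(w,a')=s\big(M_t(a)\nu_t(a')+o(1)\big).
\]
Consider the loops that avoid $K_t$ and meet both $A$ and $P$. Cutting them into their $n$ round trips shows that their mass is $\sum_{n\ge1}\operatorname{tr}(\kappa^n)/n$; compare \cite[Section~2]{Dub09}. This equals $sq_t+o(s)$. Thus $\partial_tm(K_t,A)=q_t$.

\emph{Step 3: the martingale.}
Localize so that $\eta$ stays away from $A$ and $\sup_AM_t$ stays bounded. In the identity
\[
 Q_{t+s}-Q_t=-\int(M_{t+s}-M_t)\dd\mu_t-\int M_{t+s}\dd(\mu_{t+s}-\mu_t),
\]
the first term has conditional mean zero. Summing over fine partitions and using Step~1, we see that $Q_t-\int_0^tQ_sq_s\dd s$ is a local martingale. By Step~2, $\Pi$ is a local martingale on $[0,\sigma_A)$. It takes values in $[0,1]$, so it converges as $t\uparrow\sigma_A$.

\emph{Step 4: the terminal value.}
Suppose that $\sigma_A<\infty$, and let $z=\eta_{\sigma_A}$. Let $S_j$ be the part of $K_{\sigma_A}$ at distance between $2^{-j-1}$ and $2^{-j}$ from $z$. By (L1) and Wiener's criterion, $\sum_j2^j\Cp(S_j)=\infty$. Since $\partial A$ is smooth, the loops of diameter of order $2^{-j}$ that meet both $S_j$ and $A$ have mass at least $c2^j\Cp(S_j)$. Hence $m(K_t,A)\to\infty$ and $\Pi_t\to0$.

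Suppose that $\sigma_A=\infty$, and let $t$ be the exit time of $B(0,R)$. A ball of radius $R/8$ outside $B(0,R)$ touches the tip, and $h_t\ge1/9$ at its centre. Lemma~\ref{lem:freeball} gives $\sup_AM_t\le C/R$ for large $R$. Since $\mu_t(A)\le\Cp(A)$, we get $Q_t\to1$ along these times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wellposed}\textnormal{(b)}]
We have $\Pi_0=h_A(0)=\Pp(\Gamma\cap A=\varnothing)$. So Proposition~\ref{prop:restriction} gives \eqref{eq:recovery}, and Fact~\ref{fact}(b) identifies the law of the trace. A simple curve parametrized by capacity is determined by its trace.
\end{proof}

\subsection{Two consequences}
From now on $\eta$ is LEBM. The first consequence says that the curve can go wherever Brownian motion conditioned to avoid its past can go.

\begin{corollary}\label{cor:steer}
Let $\tau$ be a finite stopping time. Let $A$ and $A'$ be $\F_\tau$-measurable compact sets with $A\subset\operatorname{int}A'$ and $\eta_\tau\notin A'$. Then
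\[
 \Pp\big(\eta(\tau,\infty)\cap A=\varnothing\mid\F_\tau\big)\ge\liminf_{w\to\eta_\tau}\frac{h_{K_\tau\cup A'}(w)}{h_\tau(w)} .
\]
\end{corollary}

\begin{proof}
Let $A_n$ be the set of points of $A$ at distance at least $1/n$ from $K_\tau$. From a fixed countable family, choose a smooth compact set that contains $A_n$ and lies in $A'\setminus K_\tau$. Optional stopping in Proposition~\ref{prop:restriction} proves the bound for $A_n$. Let $n\to\infty$, and recall that the future of a simple curve avoids its past.
\end{proof}

The second consequence says that the kernels carry all the randomness of the curve.

\begin{corollary}\label{cor:prp}
Let $(x_i)$ be dense in $\R^3\setminus\{0\}$. Then $\F_0$ is trivial, and the stable subspace generated by the processes $M(x_i)$ contains every martingale in $H^1$ that starts from zero.
\end{corollary}

\begin{proof}
By the theorem of Jacod--Yor \cite{JY77}, the assertion is equivalent to the extremality of $\Pp$ among the probability measures that make all $M(x_i)$ local martingales. A measure appearing in a convex decomposition of $\Pp$ is absolutely continuous with respect to $\Pp$. It is therefore carried by Loewner curves. By continuity and localization, it makes every $M(x)$ a local martingale. It equals $\Pp$ by Theorem~\ref{thm:wellposed}(b).
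\end{proof}

\section{Restarting the curve at a free point}\label{sec:restart}

Let $\mu$ be a finite complex measure with compact support not containing $0$, and let $u=G\mu$. Until $\eta$ hits $\supp\mu$, put
\[
 u_t=u^{K_t},\qquad f_t=u_t/h_t,\qquad N_t=f_t(\eta_t)=\int M_t\dd\mu .
\]
Then $N$ is a continuous local martingale. Inside any ball, a linear function is the potential of a measure on the boundary sphere. Taking $u(x)=e\cdot x$ thus defines a local martingale $N=e\cdot X$ for all times. Here $X$ is $\R^3$-valued, $X_0=0$, and $X$ transforms covariantly under rotations and dilations of $\eta$.

In this section we show that, with probability bounded below, $N$ goes through a time interval on which it is far from conformal.

\subsection{Ideal states}
Let $\sigma$ be the hitting time by $\eta$ of a deterministic closed cube $H$ with sides parallel to the axes. We assume that $\sigma$ is almost surely equal to the hitting time of the interior of $H$. For a given centre, this excludes only countably many side lengths. Let $y$ be the centre of the face of $H$ with the smallest first coordinate. Use coordinates in which $y$ is the origin and a given length $\rho$ is the unit. Let $\mathcal N$ be the $\eps$-neighbourhood of the negative first axis, and assume that $H$ has side between $3\eps$ and $5\eps$.

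We say that the state at $\sigma$ is \emph{$\eps$-ideal with slope $e$}, where $e\in\C^3$ and $|e|=1$, if $\supp\mu$ is disjoint from $B(0,1/\eps)$ and the following hold in that ball.
\begin{enumerate}[label=(I\arabic*),leftmargin=3em]
\item The set $K_\sigma$ lies in $\mathcal N\cap\{x_1\le0\}$.
\item For some $\F_\sigma$-measurable $a,b>0$ and $\xi\in\C$, the functions
\[
 \hat h=h_\sigma/a,\qquad \hat v=(u_\sigma-\xi h_\sigma)/(ab)
\]
satisfy $\hat h\le1+\eps$ and $|\hat v|\le5(1+|x|)$. Outside $\mathcal N$ they also satisfy $\hat h\ge1-\eps$ and $|\hat v-e\cdot x|\le\eps$.
\end{enumerate}
In words, the curve has arrived along a thread that harmonic functions hardly see. We put $\hat N=(N-\xi)/b$. The next lemma shows that ideal states can be reached.

\begin{lemma}\label{lem:reach}
For all $c_0,\eps>0$ there are $\bar\rho>0$ and $R'$ such that, for every $\lambda$, there is $p>0$ with the following property. Let $\tau$ be a finite stopping time, $z=\eta_\tau$ and $r>0$. Suppose that, on an event in $\F_\tau$, the ball $B(z,2r)$ is disjoint from $\supp\mu$, the set $K_\tau$ is $(32R',\lambda)$-tame at $(z,r)$, and some $y\in B(z,r/2)$ satisfies
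\begin{equation}\label{eq:freepoint}
 \dist(y,K_\tau)\ge c_0r,\qquad h_\tau(y)\ge c_0\sup_{B(z,r)}h_\tau,\qquad
 r|\nabla f_\tau(y)|\ge c_0\osc_{B(z,r)}f_\tau>0 .
\end{equation}
On this event, with conditional probability at least $p$, the curve reaches an $\eps$-ideal state before it leaves $B(z,r)$. Its centre can be taken arbitrarily close to $y$, and its parameters are
\[
 \rho=\bar\rho r,\qquad \xi=f_\tau(y),\qquad b=\rho|\nabla f_\tau(y)|,\qquad e=\nabla f_\tau(y)/|\nabla f_\tau(y)| .
\]
\end{lemma}

\begin{proof}
Scale so that $r=1$, and take $a=h_\tau(y)$. By \eqref{eq:freepoint} and interior derivative estimates, we can choose $\bar\rho\ll c_0\eps$ so that the following holds on $B(y,5\rho/\eps)$. The functions $\hat h$ and $\hat v$, formed with $\tau$ in place of $\sigma$, are within $\eps/3$ of $1$ and of $e\cdot x$ in the rescaled coordinates. Moving $y$ slightly, we may assume that it is the centre of a face of an admissible cube $H$ from a fixed countable family. Note that $K_\tau\cap H=\varnothing$.

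Put $r'=1/R'$. By Lemma~\ref{lem:bhp}(a), there is a polygonal path in $B(z,3/4)$ from a point $y_1$ with $|y_1-z|\approx r'/4$ to $y$. Its number of segments is bounded, and its distance from $K_\tau$ is bounded below, in terms of $c_0,R',\lambda$. Rerouting it inside the free ball about $y$, we may assume that it meets $B(y,c_0/2)$ only in its last segment, which arrives in the direction of the first axis. Let $T$ be the $w$-neighbourhood of the path, cut off at its end by a flat disc centred at $y$. Put $U=B(z,r')\cup T$.

Choose $R'$ large, depending on $c_0$ and $\eps$. Then choose $w$ small, depending also on $\lambda$. In this way $\Cp(\overline U)$ can be made as small as we wish.

Let $A$ be $\partial U$ with the open end disc removed, and let $A'$ be its closed $(w/10)$-neighbourhood. Write $h'=h_{K_\tau\cup A'}$. Let $y'$ be the point at distance $c_0/4$ straight ahead of $y$. Since $A'$ has small capacity, \eqref{eq:freepoint} gives $h'(y')\ge h_\tau(y')/2$. A Harnack chain along $T$ then gives $h'(y_1)\ge c\,h_\tau(y_1)$.

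Both $h'$ and $h_\tau$ are harmonic in $B(z,r'/2)\setminus K_\tau$. By Lemma~\ref{lem:bhp}(d) and the maximum principle, $h'/h_\tau\ge p$ near $z$, where $p>0$ depends only on $c_0,\eps,\lambda$. By Corollary~\ref{cor:steer}, with conditional probability at least $p$ the curve stays in $U$ until it hits the end disc. This happens at the hitting time $\sigma$ of $H$, and (I1) holds.

It remains to check (I2). Passing from $\tau$ to $\sigma$ subtracts from $\hat h$ and $\hat v$ their harmonic extensions from $\eta[\tau,\sigma]\subset\overline U$. On $\overline U$ both functions are bounded in terms of $c_0$ and $\bar\rho$. From a point of $B(0,1/\eps)\setminus\mathcal N$, Brownian motion hits $\overline U$ with arbitrarily small probability. This gives the estimates outside $\mathcal N$. Clearly $\hat h$ only decreases. For a general $x\in B(0,1/\eps)$, split the extension of $\hat v$ according to whether the hitting point lies in $B(0,2|x|+2)$. The two parts are at most $2|x|+3$ and $1$. Hence $|\hat v|\le5(1+|x|)$.
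\end{proof}

\subsection{The curve after an ideal state}
In an ideal state, let $\hat V$ be the total variation of $\langle\hat N,\hat N\rangle$ between the first exits after $\sigma$ from $B(0,1/2)$ and from $B(0,1)$. Let $V^e$ be the same quantity for $e\cdot X$ and LEBM started from $0$. Put
\[
 \mathcal D(e)=\E[1\wedge V^e].
\]
By scale invariance, $\mathcal D(e)=0$ if and only if $e\cdot X$ is conformal at all times.

\begin{lemma}\label{lem:restart}
Let $\mathcal S$ be a compact set of unit vectors in $\C^3$ on which $\mathcal D>0$. There are $\eps,c>0$, depending only on $\mathcal S$, such that $\E[1\wedge\hat V\mid\F_\sigma]\ge c$ whenever the state at $\sigma$ is $\eps$-ideal with slope in $\mathcal S$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $\eps_n\to0$, measures $\mu_n$, times $\sigma_n$ and events $E_n\in\F_{\sigma_n}$ of positive probability with the following properties. On $E_n$ the state is $\eps_n$-ideal, the slopes converge uniformly to some $e\in\mathcal S$, and $\E[1\wedge\hat V\mid E_n]\to0$. We work in the rescaled coordinates and write $\eps=\eps_n$ and $s=\sqrt\eps$.

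\emph{Step 1: coupling of the curves.}
We claim that, given $E_n$, the future of $\eta$ can be coupled with an LEBM $\eta^*$ from $0$ so that the following holds with probability tending to one. The two curves have initial segments inside $B(0,2s^{1/4})$, and afterwards they coincide until they leave $B(0,3/2)$.

Consider first a lattice past that is stopped on hitting $H$ and satisfies (I1) and the bounds on $\hat h$, with $2\eps$ in place of $\eps$. Its future is the loop erasure of a walk $Y$ from the tip, conditioned to avoid the past forever.

Take the cube of side $2s$ centred at the tip. Let $\pi(w)$ be the probability that an unconditioned walk from the tip leaves this cube at $w$ without returning to the past. Decompose at the last visit to the plane through the tip orthogonal to the first axis. There is no obstacle in front of this plane. Reflection therefore gives $\pi(w)\le\pi(\bar w)$ for $w$ behind the plane, where $\bar w$ is its mirror image. By the boundary Harnack inequality for a flat boundary, the values of $\pi$ on the central part of the front face are comparable. The exit law of $Y$ is proportional to $\pi\hat h$. So $Y$ leaves the cube within distance $2\eps$ of the negative axis with probability $O(\eps^2/s^2)$.

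From any other exit point, run $Y$ until it leaves $B(0,1/(2\eps))$. By the bounds on $\hat h$, its law has density at most $1+O(\eps)$ with respect to simple random walk. The two laws are thus within $O(\eps)$ in total variation. The same bounds show that $Y$ later returns to $B(0,3)$ with probability $O(\eps)$.

We can therefore couple $Y$ with a simple random walk from $0$ so that, with probability tending to one, two things happen. The walks coincide from their exits of $B(0,\sqrt s)$ until they leave $B(0,1/(2\eps))$. Moreover, they do not return to $\overline B(0,\sqrt s)$ after reaching distance $s^{1/4}$.

Stop both walks on leaving $B(0,1/(2\eps))$, and erase loops in reverse chronological order. The two erasures, read from the end, coincide until they first reach $\overline B(0,\sqrt s)$. Their remaining parts lie in $B(0,2s^{1/4})$. For each stopped walk, forward and backward erasure have the same law \cite[Section~7.2]{Law91}. The forward erasure agrees with that of the infinite walk up to its exit from $B(0,2)$, unless the walk returns to $B(0,3)$. This proves the claim on the lattice.

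Now fix $n$ and let $\delta\to0$. By the assumption on $H$, the past and the future converge jointly, and so do the escape probabilities. The indicator of $E_n$ can be approximated in $L^1$ by continuous functions of the past. Hence the coupling passes to the limit.

\emph{Step 2: convergence of the martingales.}
Let $\eta^*\subset\Gamma^*$, where $\Gamma^*$ is a Brownian trace. Consider the time window between the exits from $B(0,1/2)$ and $B(0,1)$. On the coupling event, parametrize both curves in this window by the capacity of the part traced since the window began. This clock is adapted to each curve and is the same for both. Write $\hat h_t$ and $\hat v_t$ for the functions $\hat h$ and $\hat v$ with the new part of $\eta$ removed from the domain.

By (I2), Brownian motion from a fixed point off the axis hits $K_\sigma$ before leaving $B(0,1/\eps)$ with probability tending to zero. The same holds for hitting $B(0,2s^{1/4})$. So, at such points, $\hat h_t$ and $\hat v_t$ converge to $h_{K_t^*}$ and $(e\cdot x)^{K^*_t}$ in probability, uniformly over the window. The functions $\hat v_t$ are uniformly bounded on $B(0,2)$.

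During the window, $\eta^*$ stays at positive distance from the closed negative axis. With probability tending to one, the whole past of $\eta$ near its tip is therefore a subset of $\Gamma^*$. Proposition~\ref{prop:continuity}, applied to $\Gamma^*$, shows that the ratios $\hat v_t/\hat h_t$ are equicontinuous at the tip. Hence $\hat N-e\cdot X^*\to0$ in probability, uniformly over the window.

When continuous local martingales converge in law, their brackets converge jointly with them \cite[Section~VI.6]{JS03}. Total variation is lower semicontinuous. Thus $\mathcal D(e)\le\liminf\E[1\wedge\hat V\mid E_n]=0$, a contradiction.
\end{proof}

\subsection{No linear function gives a conformal martingale}
The hypothesis of Lemma~\ref{lem:restart} in fact holds for all slopes.

\begin{proposition}\label{prop:nonconformal}
We have $\mathcal D(e)>0$ for every unit vector $e\in\C^3$.
\end{proposition}

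\begin{proof}
First, $X$ is not constant. Apply Lemma~\ref{lem:reach} with $\tau=0$, $u(x)=x_1$, $y=(1,0,0)$ and small $\eps$. In the resulting ideal state a free ball touches the tip, so Lemma~\ref{lem:freeball} gives $|\hat N_\sigma|\le C$. Hence the first coordinate of $X_\sigma$ is close to $1$ with positive probability.

Suppose that $e\cdot e\ne0$ and that $e\cdot X$ is conformal. By rotation invariance, $(Oe)\cdot X$ is conformal for every rotation $O$. Averaging the bracket over $O$ gives
\[
 \tfrac13(e\cdot e)\sum_i\langle X^i,X^i\rangle\equiv0 .
\]
Then $X$ is constant, which is false. So $\mathcal D(e)>0$ whenever $e\cdot e\neq0$.

Now suppose that $e\cdot e=0$. Take $u(x)=e\cdot x$ and $\tau=1$, so that $\Cp(K_\tau)=1$. At infinity,
\[
 h_\tau=1-|x|^{-1}+O(|x|^{-2}),\qquad u_\tau=e\cdot x+O(|x|^{-1}),
\]
and these expansions may be differentiated. Therefore
\[
 \nabla f_\tau=\Big(1+\frac1{|x|}\Big)e-\frac{(e\cdot x)\,x}{|x|^3}+O(|x|^{-2}),
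 \qquad
 \nabla f_\tau\cdot\nabla f_\tau=-\frac{2(e\cdot x)^2}{|x|^3}+O(|x|^{-2}).
\]
The main term has order $|x|^{-1}$ in any direction where $e\cdot x\ne0$. So, almost surely, there is $y\notin K_\tau$ with $\nabla f_\tau(y)\cdot\nabla f_\tau(y)\ne0$.

With positive probability, \eqref{eq:freepoint} holds for such a $y$ with deterministic $r$ and $c_0$, and the slope lies in a deterministic compact subset of $\{e':e'\cdot e'\ne0\}$. Choose $\eps$ from Lemma~\ref{lem:restart} for this compact set, and then $R'$ from Lemma~\ref{lem:reach}. Almost surely $K_\tau\subset\Gamma$ is $(32R',\lambda)$-tame at $(\eta_\tau,r)$ for some $\lambda$. The two lemmas now show that $\langle e\cdot X,e\cdot X\rangle$ is not identically zero.
\end{proof}

\section{The noise is one-dimensional}\label{sec:noise}

We now apply Section~\ref{sec:restart} at typical times and at most scales. Keep its notation. Let $\Lambda=\langle N,\bar N\rangle$, and let $V$ be the total variation process of $\langle N,N\rangle$.

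\begin{proposition}\label{prop:main}
There is an absolute constant $c>0$ such that, for every $\mu$, almost surely $\mathrm dV\ge c\dd\Lambda$ until $\eta$ hits $\supp\mu$.
\end{proposition}

\begin{proof}
Put $O_t(r)=\osc_{B(\eta_t,r)}f_t$, where the oscillation is the diameter of the image. For small $r$, this is increasing in $r$ and, by Proposition~\ref{prop:continuity}, continuous in $t$. By localization, we work before a stopping time $\zeta$ up to which $\eta$ stays in a compact set disjoint from $\supp\mu$, and $|N_t|+O_t(r_0)$ stays bounded for some $r_0>0$.

Throughout, $r=2^{-j}$ is small. The \emph{cell} of a stopping time $\tau$ is the interval from $\tau$ until $\eta$ leaves $B(\eta_\tau,r)$. Its duration is at most $r$, by subadditivity of capacity. Take $\lambda_1$ from Proposition~\ref{prop:most} with $R=128$ and $\theta=1/10$. Say that $t$ is \emph{$r$-tame} if $K_t$ is $(128,\lambda_1)$-tame at $(\eta_t,r)$.

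\emph{Step 1: an upper bound in a cell.}
Let $\tau$ be $r$-tame, and write $z=\eta_\tau$ and $O=O_\tau(64r)$. We claim that
\begin{equation}\label{eq:upper}
 |N_t-N_\tau|\le CO\quad\text{in the cell},\qquad\text{and hence}\qquad \E[\Lambda(\text{cell})\mid\F_\tau]\le CO^2 .
\end{equation}
On $B(z,64r)$ we have $|u_\tau-N_\tau h_\tau|\le Oh_\tau$. Subtracting the harmonic extension from $\eta[\tau,t]$ gives $|u_t-N_\tau h_t|\le2Oh_\tau$ there.

Consider the point of $\partial B(z,8r)$ where $h_\tau$ is largest. Brownian motion from it hits $\overline B(z,r)$ with probability $1/8$, so $h_t\ge\frac78h_\tau$ at that point. The sets $K_t$ and $K_\tau$ agree outside $\overline B(z,r)$. Lemma~\ref{lem:bhp}(d) therefore gives $h_\tau\le Ch_t$ on the whole sphere. By the maximum principle, $|u_t-N_\tau h_t|\le COh_t$ inside it. This proves \eqref{eq:upper}.

\emph{Step 2: the oscillation doubles at most scales.}
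Any closed adapted set of times can be covered by cells with disjoint interiors that start in the set. Indeed, start each cell at the first time of the set at or after the end of the previous one.

The expected number of cells that start before $\zeta$ is $O(r^{-2})$. To see this, note that LERW visits its points in the order of their last visits by the walk. The expected maximal number of successive displacements of size $r/2$ made by the walk within a bounded region is $O(r^{-2})$. The bound passes to the limit by Fatou's lemma.

Apply this covering to the $r$-tame times with $O_t(64r)\le r^{3/2}$. By \eqref{eq:upper}, their expected $\Lambda$-measure is $O(r)$. This is summable over $j$, so $\Lambda$-almost every time belongs to only finitely many of these sets. By Proposition~\ref{prop:most}, for large $n$ every time is $2^{-j}$-tame for some $j\in[n+6,1.2n]$. Since $O_t$ is increasing, we conclude that, for $\Lambda$-almost every $t$,
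\[
 O_t(2^{-n})\ge2^{-2n}\quad\text{for all large }n .
\]
Now sum $\log_2\big(O_t(64r)/O_t(r/8)\big)$ over $j\le n$. The terms are nonnegative and their sum is at most $18n+O(1)$. With $D=2^{200}$, it follows that
\begin{equation}\label{eq:doubling}
 O_t(64r)\le D\,O_t(r/8)
\end{equation}
fails for at most $n/10$ of the indices $j\le n$, when $n$ is large.

\emph{Step 3: a lower bound in a cell.}
Let $\tau$ be $r$-tame and satisfy \eqref{eq:doubling}, with $O=O_\tau(64r)>0$. We apply Lemma~\ref{lem:bhp}, at scale $r$ about $z$, to the annuli $U$ of radii $r/9,r/7$ and $U'$ of radii $r/16,r/4$. Take $y_0\in U$ at distance at least $cr$ from $K_\tau$, and put $v=u_\tau-f_\tau(y_0)h_\tau$.

By \eqref{eq:doubling} and the maximum principle, $\sup_U|v|/h_\tau\ge O/(2D)$. By Lemma~\ref{lem:bhp}(b), $\sup_{U'}|v|\le CO\sup_Uh_\tau$. Now use Lemma~\ref{lem:bhp}(c) with $\eps=1/(4CD)$. It gives a point of $U'$, at distance at least $cr$ from $K_\tau$, where $|f_\tau-f_\tau(y_0)|\ge cO$.

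Join this point to $y_0$ by the path of Lemma~\ref{lem:bhp}(a). Somewhere on the path, $r|\nabla f_\tau|\ge cO$. Together with Lemma~\ref{lem:bhp}(b), this gives a point $y\in B(z,r/2)$ that satisfies \eqref{eq:freepoint} and $r|\nabla f_\tau(y)|\ge c_0O$, with an absolute constant $c_0$.

By Proposition~\ref{prop:nonconformal}, Lemma~\ref{lem:restart} applies to the whole unit sphere of $\C^3$. Take $\eps$ from that lemma and $R'$ from Lemma~\ref{lem:reach}. Then take $\lambda_2$ from Proposition~\ref{prop:most} with $R=32R'$ and $\theta=1/10$. Call a time $t$ \emph{$r$-good} if it is $r$-tame, satisfies \eqref{eq:doubling}, and $K_t$ is $(32R',\lambda_2)$-tame at $(\eta_t,r)$. The set of such times is closed and adapted.

If $\tau$ is $r$-good, Lemmas~\ref{lem:reach} and~\ref{lem:restart} apply with $b\ge\bar\rho c_0O$, and the window of Lemma~\ref{lem:restart} lies inside the cell. Combining this with \eqref{eq:upper}, we obtain
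\begin{equation}\label{eq:cell}
 \E[V(\text{cell})\mid\F_\tau]\ge cO^2\ge c'\,\E[\Lambda(\text{cell})\mid\F_\tau],
\end{equation}
with absolute constants. If $O=0$, then \eqref{eq:cell} holds by \eqref{eq:upper}.

\emph{Step 4: summation.}
Let $\varphi\ge0$ be bounded, continuous and adapted, and zero after $\zeta$. Cover the $r$-good times by cells as in Step~2. Multiply \eqref{eq:cell} by $\varphi_\tau$ and sum over the cells. Their durations tend to zero with $r$. By \eqref{eq:upper}, $N$ is uniformly bounded up to the end of the last cell, so $\Lambda$ and $V\le\Lambda$ are bounded in $L^2$ there. Hence, as $j\to\infty$,
\[
 \E\int\varphi\dd V\ge c'\,\E\int\varphi_t\one_{\{t\text{ is }2^{-j}\text{-good}\}}\dd\Lambda_t-o(1).
\]
By Proposition~\ref{prop:most} and Step~2, for $\Lambda$-almost every $t$ the good indices $j$ have lower density at least $7/10$. Average over $j\le n$ and use Fatou's lemma. We get
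\[
 \E\int\varphi\dd V\ge\tfrac7{10}\,c'\,\E\int\varphi\dd\Lambda .
\]
Such processes $\varphi$ generate the predictable $\sigma$-field before $\zeta$, and $V$ and $\Lambda$ are continuous and adapted. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
Let $(x_i)$ be dense in $\R^3\setminus\{0\}$. Put $\Theta=\sum_i2^{-i}\arctan\langle M(x_i),M(x_i)\rangle$, and write
\[
 \mathrm d\langle M(x_i),M(x_j)\rangle_t=a_t^{ij}\dd\Theta_t ,
\]
with $a$ predictable. Fix $i\neq j$, and let $\mathbf a_t$ be the corresponding $2\times2$ block of $a_t$. Apply Proposition~\ref{prop:main} to $\mu=\alpha_1\delta_{x_i}+\alpha_2\delta_{x_j}$, for $\alpha$ in a countable dense subset of $\C^2$. By continuity, for $\Theta$-almost every $t$,
\[
 |\alpha\cdot\mathbf a_t\alpha|\ge c\;\bar\alpha\cdot\mathbf a_t\alpha\qquad\text{for all }\alpha\in\C^2 .
\]
If $\mathbf a_t$ were positive definite, the vector $\alpha=\mathbf a_t^{-1/2}(1,\sqrt{-1})$ would make the left side zero and the right side positive. So every such block is singular, and the nonnegative definite matrix $a_t$ has rank at most one.

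Let $I_t$ be the first index $i$ with $a_t^{ii}>0$, and define
\[
 W=\sum_i\int\one_{\{I_t=i\}}(a_t^{ii})^{-1/2}\dd M_t(x_i),\qquad
 k_t(x_i)=a_t^{iI_t}\,(a_t^{I_tI_t})^{-1/2},
\]
with $k_t=0$ when there is no such index. Then $W$ is a continuous local martingale with bracket at most $\Theta$. Because $a_t$ has rank at most one, $M(x_i)-\int k(x_i)\dd W$ has zero bracket and is therefore constant. The stable subspace generated by $W$ thus contains all the processes $M(x_i)-M_0(x_i)$. By Corollary~\ref{cor:prp} and localization, every local martingale is a constant plus a stochastic integral against $W$. Applying this to $M(x)$, and recalling Lemma~\ref{lem:hadamard}, gives \eqref{eq:sle}.
\end{proof}

\end{document}
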